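\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\OPT}{\mathsf{OPT}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\dist}{\mathsf{dist}}
\DeclareMathOperator{\lev}{\mathsf{lev}}
\DeclareMathOperator{\cp}{\mathsf{cap}}

\title{Optimal Online Metric Matching in Fixed Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\emph{Online metric matching} is largely motivated by applications in the plane. There, the best known competitive ratio against an oblivious adversary has been $O(\log n)$ since 2012, while the best lower bound is $\Omega(\sqrt{\log n})$.
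We close this gap with an $O(\sqrt{\log n})$-competitive randomized algorithm for every normed space of fixed dimension.
The same framework gives an $o(\log n)$ ratio for all doubling metrics, and the optimal deterministic ratio $\Theta(n^{1-1/m})$ in dimension $m\ge2$.
Our approach relocates each request by a local search under randomly \emph{tilted} distances, and then serves it on a tree.
The guarantees depend only on the number of requests seen so far. They therefore also yield an optimal $O(\sqrt{\log k})$ guarantee in fixed dimension when a prediction is available once every $k$ rounds.
\end{abstract}

\section{Introduction}\label{sec:intro}

In \emph{online metric matching}, $n$ servers occupy known points of a metric space, and $n$ requests are revealed one by one. Each request must be assigned at once, and permanently, to an unused server. The algorithm pays the total distance between assigned pairs. The standard example is dispatching drivers to riders in a city.

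In general metrics, the optimal deterministic competitive ratio is $2n-1$ \cite{KP93,KMV94}. Randomized algorithms achieve $O(\log^2 n)$ \cite{BBGN14} and cannot beat $\Omega(\log n)$ \cite{MNP06}.

These lower bounds use star metrics, which do not occur in low dimension. For doubling metrics, including $\R^m$ for fixed $m$, Gupta and Lewi \cite{GL12} gave a randomized $O(\log n)$-competitive algorithm. This has remained the best known ratio even in the Euclidean plane; see \cite{GRV26} for a recent account. The best lower bound is $\Omega(\sqrt{\log n})$, proved on the line by Peserico and Scquizzato \cite{PS23}. For deterministic algorithms in $\R^m$, Nayyar and Raghvendra \cite{NR17} placed the ratio between $\Omega(n^{1-1/m})$ and $O(n^{1-1/m}\log^2 n)$.

These gaps carry over to algorithms with predictions. Shin and Vajanopath \cite{SV26} study \emph{parsimonious} algorithms, which receive one prediction every $k$ rounds and run a classical algorithm in between. They obtain a randomized factor of $O(\log n\log k)$ in general metrics, and they ask for randomized guarantees that depend on $k$ alone. Their reduction shows that the main obstacle is the classical problem itself.

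\paragraph{Our Contributions}
We determine the competitive ratio of online metric matching in every fixed dimension $m\ge 2$, with and without randomization. Let $\OPT_t$ be the minimum cost of matching the first $t$ requests to distinct servers. Throughout, hidden constants depend only on the dimension.

\begin{theorem}\label{thm:normed}
For every normed space of fixed dimension, there is a randomized online algorithm whose expected cost after $t$ rounds is $O(\sqrt{\log (t+1)})\cdot\OPT_t$ for every $t$. The resulting competitive ratio $O(\sqrt{\log n})$ is optimal.
\end{theorem}

\begin{theorem}\label{thm:doubling}
For every metric of fixed doubling dimension, there is a randomized online algorithm whose expected cost after $t$ rounds is
$O\big((\log (t+4))^{3/4}(\log\log (t+4))^{1/4}\big)\cdot\OPT_t$ for every $t$.
\end{theorem}

\begin{theorem}\label{thm:det}
For every normed space of fixed dimension $m\ge2$, there is a deterministic online algorithm whose cost after $t$ rounds is $O(t^{1-1/m})\cdot\OPT_t$ for every $t$. The resulting competitive ratio $O(n^{1-1/m})$ is optimal.
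\end{theorem}

As a consequence, we answer the question of Shin and Vajanopath in fixed dimension. With one prediction every $k\ge2$ rounds and total prediction error $\eta$, the expected cost can be made $O(\sqrt{\log k})\cdot(\OPT_n+\eta)$. The factor is optimal even when the predictions are perfect (Corollary~\ref{cor:pars} and Theorem~\ref{thm:lower}).

The $O(\log n)$ bound of Gupta and Lewi comes from a random tree embedding, which may lose $\Omega(\OPT_n)$ at each of $\log n$ scales. We also finish on a tree, but we first move each request to a cell of the tree, called its \emph{slot}. The slots are chosen so that each can be served from within.

To choose them, we run a local search on an auxiliary matching. Consider a request whose nearest available server is at distance about $\ell$. It may enter the auxiliary matching only if this raises the cost by at most $\varepsilon\ell$. Otherwise it opens a slot of size about $\ell$. We charge these slots to an offline matching that may reject requests at a penalty of $\varepsilon\ell$. Each slot is explained either by a rejected request or by a long alternating path whose two states cost nearly the same.

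Rejections account for $O(\OPT_n/\varepsilon)$ over all scales together. To make the near-ties rare, we add a random linear function of $s-r$ to the cost of each pair $(r,s)$. The offline optimum is concave in this \emph{tilt}, and each near-tie contributes to its curvature. It follows that near-ties account for only $O(\varepsilon\,\OPT_n)$ per scale. Taking $\varepsilon\approx1/\sqrt{\log n}$ balances the two terms.

Appendix~\ref{app:rel} discusses further related work and the origins of the tools we use.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Online Metric Matching}
Let $(V,d)$ be the metric, $S$ the set of $n$ servers, and $R_t=\{r_1,\dots,r_t\}$ the first $t$ requests. Servers and requests are distinct objects even when they share a location. The adversary is oblivious, and logarithms are to base $2$. For multisets of equal size, $\dist(A,B)$ is the minimum cost of a perfect matching between them. It satisfies the triangle inequality and depends only on the signed difference $A-B$.

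Following \cite{SV26}, an algorithm is \emph{strongly $\rho$-competitive} if its expected cost after $t$ rounds is at most $\rho(t)\cdot\OPT_t$ for all $t$. Moving each request to its nearest server location costs at most $\OPT_t$ and at most doubles $\OPT_t$. We may thus assume that $V$ is the finite set of server locations.

\paragraph{Recourse and Guessing}
We use two standard reductions, both proved in Appendix~\ref{app:deferred}. The first is the Follow-the-Prediction guarantee of Antoniadis et al.\ \cite{ACEPS23}.

\begin{lemma}\label{lem:ftp}
Suppose a set $P_t\subseteq S$ of size $t$ is revealed in each round $t$, and $P_0=\emptyset$. There is a deterministic online algorithm whose cost after $t$ rounds is at most $\sum_{i\le t}\dist(P_i,P_{i-1}\cup\{r_i\})$.
\end{lemma}

\begin{lemma}\label{lem:guess}
Let $\rho$ be one of the three ratios in Theorems~\ref{thm:normed}--\ref{thm:det}, and let $N_0\ge2$ be a constant. Suppose that for all $G>0$ and $N\ge N_0$ there is an online algorithm whose expected cost after $t$ rounds is $O(G\rho(t))$ whenever $\OPT_t\le G$ and $t\le N\le\max\{N_0,t^2\}$. Then there is a strongly $O(\rho)$-competitive algorithm. It is deterministic if the given algorithms are.
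\end{lemma}

From now on $G$ and $N$ are fixed, and we consider only rounds $t\le N$ with $\OPT_t\le G$.

\paragraph{Cells}
Let $m$ be the dimension of the normed space, or the doubling dimension of the metric. In both cases the following packing bound holds: a set of diameter at most $\Lambda$ whose points are pairwise at least $\lambda\le\Lambda$ apart has at most $(4\Lambda/\lambda)^m$ points.

Fix a constant $\sigma\ge5$ with $\sigma\ge2(1+m\ln(8\sigma))$, and put $\ell_j:=\sigma^jG/N$ for $j\in\mathbb Z$. We build a net-tree. Let $Y_j=V$ for all sufficiently small $j$. For larger $j$, let $Y_j$ be a maximal $(\ell_j/4)$-separated subset of $Y_{j-1}$. Give each point of $Y_{j-1}$ a nearest point of $Y_j$ as its parent.

The points descending from one element of $Y_j$ form a \emph{level-$j$ cell} $C$, and we write $\ell(C):=\ell_j$. Cells of different levels are regarded as different even if they are equal as sets. The level-$j$ cells partition $V$, and each has diameter at most $\ell_j$. Each has at most $(8\sigma)^m$ children and contains $O((\ell_j/\ell_i)^m)$ cells of level $i\le j$.

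For a level-$j$ cell $C$, let $C^+$ be the union of the level-$j$ cells within distance $3\ell_j$ of $C$. For every $x\in C$, the set $C^+$ contains all points within $3\ell_j$ of $x$, and only points within $5\ell_j$ of $x$. By the packing bound, there is a constant $\kappa$ such that
\begin{itemize}
\item each $C^+$ consists of at most $\kappa$ cells; and
\item the level-$j$ cells can be split into $\kappa$ classes, within each of which the sets $C^+$ are disjoint.
\end{itemize}

\paragraph{Tilts and Penalties}
A \emph{tilt} is a $\frac12$-Lipschitz function $g:V\to\R$. It defines the cost
\[
c(r,s):=d(r,s)+g(s)-g(r),\qquad\text{so that}\qquad \tfrac12d(r,s)\le c(r,s)\le\tfrac32d(r,s).
\]
Put $\Gamma:=13\sigma^2$. The algorithm takes a tilt $g$ and a \emph{slack} $0<\varepsilon\le1/(32\Gamma\sigma)$. Let $b_j:=\varepsilon\ell_j$, and let $h$ be the least integer with $b_h\ge2G$. Then $1\le h=O(\log(N/\varepsilon))$.

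The remaining definitions are used only in the analysis. Fix the last round $t$ under consideration. Extend $R_t$ to a set $R$ of $n$ requests by adding one request at each server left unused by an optimal matching of $R_t$. Then $R$ and $S$ have a perfect matching $J$ of length at most $G$, with at most $N$ edges of nonzero length.

For a matching $M$ between $R$ and $S$, let $u(M)$ be the number of unmatched requests. Define
\[
F(g,b):=\min_M\big\{c(M)+b\cdot u(M)\big\}.
\]
This makes sense for every function $g$ and is concave in $g$. If $g$ is a tilt, then $0\le F(g,b)\le c(J)\le\frac32G$. Let $M_j$ attain $F(g,b_j)$, with ties broken by a fixed order, and let $u_j:=u(M_j)$.

\begin{definition}[Chain]\label{def:chain}
A \emph{$j$-chain} is a sequence of distinct edges $(x_0,y_0),\dots,(x_p,y_p)$ of $M_j$, with $x_i\in R$ and $y_i\in S$, such that $\ell_j\le d(x_0,y_p)\le3\ell_j$ and
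\[
\sum_{i<p}c(x_{i+1},y_i)-\sum_{i\le p}c(x_i,y_i)\le\Gamma\sigma b_j .
\]
Let $\nu_j$ be the maximum number of vertex-disjoint $j$-chains.
\end{definition}

To \emph{flip} a sequence of edges $(x_0,y_0),\dots,(x_p,y_p)$ means to replace it by the edges $(x_{i+1},y_i)$ for $i<p$. This leaves $x_0$ and $y_p$ unmatched. A chain is thus a sequence with distant ends that is cheap to flip.

\section{Algorithms}\label{sec:alg}

All our algorithms are instances of one meta-algorithm, which has the following guarantee.

\begin{theorem}\label{thm:main}
For every tilt $g$ and slack $\varepsilon$, there is a randomized online algorithm whose expected cost after $t$ rounds is
\[
O\Big(\frac G\varepsilon+\sum_{j=1}^h\ell_j\nu_j\Big).
\]
\end{theorem}

In round $i$, the meta-algorithm deterministically picks a cell $T_i$, called a \emph{slot}. The slots are \emph{feasible}: in every round $i$, one can choose distinct servers from $T_1,\dots,T_i$, one from each. Section~\ref{sec:serve} shows how to serve feasible slots. Sections~\ref{sec:construct} and~\ref{sec:analysis} construct and analyze the slots, and Section~\ref{sec:apply} chooses the tilt.

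\subsection{Serving Slots}\label{sec:serve}

This step combines the reassignment framework of Bansal et al.\ \cite{BBGN14} with the random choice of subtrees of Gupta and Lewi \cite{GL12}.

\begin{lemma}\label{lem:serve}
Given feasible slots online, one can choose distinct servers $s_1,s_2,\dots$ online such that
\[
\E\sum_{i\le t}d(T_i,s_i)\le\sigma\sum_{i\le t}\ell(T_i).
\]
If $m\ge2$, one can also choose them deterministically such that
$\sum_{i\le t}d(T_i,s_i)=O\big(t^{1-1/m}(\sum_{i\le t}\ell(T_i)^m)^{1/m}\big)$.
\end{lemma}

\begin{proof}
Each slot independently draws a uniformly random order on the children of every cell. It ranks the servers it contains in the resulting depth-first order, with co-located servers ordered by index. Slots of lower level have higher priority, and ties are broken by arrival time.

In every round, the slots present choose in order of priority, each taking its first server that is not yet taken. This succeeds by feasibility, because any higher-priority slot that meets $T_i$ is contained in $T_i$.

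When $T_t$ arrives, it takes a server of $T_t$. This may displace one slot of lower priority, which \emph{moves} to a later server in its own order, possibly displacing another, and so on. All other slots keep their servers. The sequence ends at a server that was not held before, and we let $s_t$ be this server. Thus $d(T_t,s_t)$ is at most the total length of the moves in round $t$.

The \emph{height} of a move between distinct locations is the least $j$ such that both lie in one level-$j$ cell. A move of height $j$ has length at most $\ell_j$, and it takes the slot into a level-$(j-1)$ cell that it has never visited.

Fix a slot $T_i$ and the orders of all other slots. The set of servers held by higher-priority slots grows with time and does not depend on the orders drawn by $T_i$. Let $\tau(C)\le\infty$ be the first round in which this set contains all servers of the cell $C$. If $T_i$ ever visits a proper descendant $C$, then $C$ precedes every other sibling $C'$ with $\tau(C')\ge\tau(C)$. Among the children of one cell, the expected number with this property is at most $1+\ln((8\sigma)^m)\le\sigma/2$. By independence, $T_i$ visits at most $(\sigma/2)^q$ cells $q$ levels below it in expectation. Its expected total movement is therefore at most
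$\sum_{q\ge1}(\sigma/2)^q\sigma^{1-q}\ell(T_i)=\sigma\ell(T_i)$.

For the deterministic bound, use any fixed orders and put $Z:=\sum_i\ell(T_i)^m$. If the largest height in round $i$ is $j$, all moves of that round lie in one level-$j$ cell, so $d(T_i,s_i)\le\ell_j$. Counting level-$(j-1)$ cells shows that there are $O(Z/\ell_j^m)$ moves of height $j$ in total. For every $\lambda>0$, the cost is thus at most
\[
t\lambda+\sum_{j:\,\ell_j>\lambda}O(Z/\ell_j^{m-1})=O(t\lambda+Z/\lambda^{m-1}).
\]
Take $\lambda=(Z/t)^{1/m}$.
\end{proof}

\subsection{Construction of Slots}\label{sec:construct}

The construction never looks at the servers chosen in Lemma~\ref{lem:serve}. It keeps its own record, in which every server is \emph{live} or \emph{dead}. All servers start live, and a server dies once the slots force it to be used.

\paragraph{Levels}
A cell $C$ is \emph{deep} if $C^+$ contains no live server. We maintain regions $D_0,D_1,\dots,D_h$. We always have $D_0=V$. For $j\ge1$, the region $D_j$ is the union of the level-$j$ cells that were deep when $D_j$ was last \emph{refreshed}. The regions are refreshed in the order $1,\dots,h$, both at the start and whenever servers die. Put
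\[
\lev(x):=\max\{j:x\in D_j\},\qquad w(x):=\ell_{\lev(x)}.
\]
The \emph{home} of $x$ is the cell of level $\lev(x)$ that contains $x$.

\paragraph{States of Requests}
Every request that has arrived is in exactly one of four states.
\begin{itemize}
\item It may be \emph{settled}. The set $A$ of settled requests comes with a set $B$ of equally many dead servers. Let $W(A,B)$ be the minimum $c$-cost of a perfect matching between $A$ and $B$.
\item It may be \emph{hosted} by a dead server outside $B$. Each such server hosts exactly one request.
\item It may be \emph{parked}, in which case it holds one slot. A slot is \emph{open} while some request holds it.
\item It may be \emph{active}. At most one request is active at a time.
\end{itemize}
A request $r\notin A$ \emph{can settle at} a server $s\notin B$ if $\lev(r)\ge1$, $d(r,s)\le w(r)$, and
\[
W(A+r,B+s)\le W(A,B)+\varepsilon w(r).
\]
Such a server is dead, because the home of $r$ is deep. Hence it hosts a request. A pair $(r,s)\in A\times B$ is \emph{releasable} if
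\[
W(A-r,B-s)\le W(A,B)-\Gamma\varepsilon\max\{w(s),d(r,s)\}.
\]

To \emph{stabilize} means to apply the following two operations, in any order, until neither applies. The state is then called \emph{stable}.
\begin{description}
\item[Release.] If $(r,s)$ is releasable, remove $r$ from $A$ and $s$ from $B$, and let $s$ host $r$.
\item[Swap.] If a request $r$ hosted by $s'$ can settle at $s$, add $r$ to $A$ and $s$ to $B$. If $s\ne s'$, the request that was hosted by $s$ becomes hosted by $s'$.
\end{description}

A cell of level at most $h$ is \emph{full} if the number of open slots in its subtree is positive and equals its number of live servers.

\paragraph{Algorithm Description}
In round $t$, the active request is initially $a:=r_t$. We perform three steps.
\begin{enumerate}
\item Call a request \emph{eligible} if it is $a$, or if it is parked and lies in the home of $a$. While some eligible request $r$ can settle at some server $s$, perform the following operation and then stabilize.

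\textbf{Push.} If $r\ne a$, then $a$ takes over the slot of $r$ and becomes parked. Add $r$ to $A$ and $s$ to $B$. The request that was hosted by $s$ becomes the active request $a$.

\item Let $j:=\lev(a)$. We show below that $j<h$, so the level-$(j+1)$ cell $C$ containing $a$ is not deep. Let $T_t$ be a level-$(j+1)$ cell in $C^+$ that contains a live server. Park $a$ with the new slot $T_t$.

\item If some cell is full, take a full cell of highest level. Kill its live servers, and close the slots in its subtree. The holders of these slots become hosted by the killed servers, each by a server inside its own slot. Stabilize. Then, for $j=1,\dots,h$, refresh $D_j$ and stabilize again.
\end{enumerate}

\begin{lemma}\label{lem:inv}
The construction has the following properties.
\begin{enumerate}
\item[(a)] Step 3 is well defined, and the slots are feasible.
\item[(b)] The regions are nested, all points in the home of $x$ have level $\lev(x)$, and
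\begin{equation}\label{eq:lip}
w(x)\le\max\{\sigma w(y),\,d(x,y)/2\}\qquad\text{for all }x,y\in V.
\end{equation}
\item[(c)] Suppose a slot is opened by a request with home $C$. While the slot is open, its holder $r$ has home $C$, and every point of the slot is within $5\sigma w(r)$ of $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We claim that, between rounds, each cell of level at most $h$ either has fewer open slots in its subtree than live servers, or has none of either. Step 2 adds one slot at a cell with a live server. Afterwards no cell has more open slots than live servers, and all full cells are ancestors of $T_t$ or $T_t$ itself. Since cells form a laminar family, the open slots can be assigned greedily to distinct live servers inside them. This gives the assignment in Step 3. That step reduces both counts equally in all higher ancestors, which restores the claim. Every closed slot received its own server when it was closed, so all slots together are feasible.

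(b) Let $x\in D_j$ with $j\ge1$, and let $d(x,y)\le2\ell_j$. Let $C$ be the level-$j$ cell of $x$, and $C'$ the level-$(j-1)$ cell of $y$. Since $2\ell_j+5\ell_{j-1}\le3\ell_j$, we have $(C')^+\subseteq C^+$. Lower regions are refreshed first, so $y\in D_{j-1}$. This proves nestedness and \eqref{eq:lip}. The claim about homes holds because each $D_j$ is a union of level-$j$ cells.

(c) An open slot contains a live server by (a). Hence the parent of $C$ is not deep, and the points of $C$ keep their level. A push passes a slot only between requests with the same home. The distance bound holds because the slot lies in $P^+$, where $P$ is the parent of $C$.
\end{proof}

\subsection{Analysis}\label{sec:analysis}

We first bound the number of requests that cannot settle. For a level-$j$ cell $C$ with $1\le j\le h$, let $\cp(C)$ be the number of requests in $C^+$ unmatched by $M_j$, plus the maximum number of disjoint $j$-chains contained in $C^+$. This quantity does not depend on the round. Using the $\kappa$ classes of cells, we get
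\begin{equation}\label{eq:capsum}
\sum_{C\text{ of level }j}\cp(C)\le\kappa(u_j+\nu_j).
\end{equation}

\begin{lemma}\label{lem:cap}
Let $C$ be a cell of level $j$, where $1\le j\le h$. In a stable state, at most $\cp(C)$ unsettled requests with home $C$ are unable to settle.
\end{lemma}

\begin{proof}
Let $K$ be a matching attaining $W(A,B)$, and let $x_0$ be such a request. Follow the alternating path in which $y_i$ is the $M_j$-partner of $x_i$, and $x_{i+1}$ is the $K$-partner of $y_i$. Stop at the first index $p$ at which one of the following holds:
\begin{enumerate}
\item[(i)] $x_p$ is unmatched in $M_j$;
\item[(ii)] $d(x_0,y_p)>\ell_j$;
\item[(iii)] $d(x_0,y_p)\le\ell_j$ and $y_p\notin B$.
\end{enumerate}
Since $K$ does not cover $x_0$, the path is simple, and the paths of different such requests are vertex-disjoint.

We first show that the path stays in $C^+$. Every edge of $M_j$ has $c$-cost at most $b_j$, and hence length at most $2b_j\le\ell_j$. For $i<p$ we have $d(x_0,y_i)\le\ell_j$, so \eqref{eq:lip} gives $w(y_i)\le\sigma\ell_j$. The pair $(x_{i+1},y_i)\in K$ is not releasable. Its length $\lambda$ therefore satisfies
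\[
\lambda/2\le c(x_{i+1},y_i)<\Gamma\varepsilon\max\{\sigma\ell_j,\lambda\}.
\]
As $\Gamma\sigma\varepsilon\le1/32$, this forces $\lambda\le\ell_j$. Thus every $x_i$ is within $2\ell_j$ of $x_0$, and every $y_i$ is within $3\ell_j$ of $x_0$.

Case (iii) is impossible. Flipping $(x_0,y_0),\dots,(x_p,y_p)$ cannot improve $M_j$, so
\[
\sum_{i\le p}c(x_i,y_i)-\sum_{i<p}c(x_{i+1},y_i)\le b_j=\varepsilon w(x_0).
\]
Augmenting $K$ along the path would then show that $x_0$ can settle at $y_p$.

In case (ii) we have $p\ge1$. In $K$, replace the edges $(x_{i+1},y_i)$ for $i<p$ by the edges $(x_i,y_i)$ for $0<i<p$. The result is a perfect matching between $A-x_p$ and $B-y_0$. The pair $(x_p,y_0)$ is not releasable, and both $w(y_0)$ and $d(x_p,y_0)\le3\ell_j$ are at most $\sigma\ell_j$. Hence
\[
\sum_{i<p}c(x_{i+1},y_i)-\sum_{0<i<p}c(x_i,y_i)<\Gamma\sigma b_j .
\]
Since $c\ge0$, the path is a $j$-chain.

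Each path thus ends at an unmatched request in $C^+$ or is a chain in $C^+$. The paths are disjoint, so the lemma follows.
\end{proof}

\begin{lemma}\label{lem:reject}
We have $\sum_{j=1}^h\ell_ju_j\le2G/\varepsilon$ and $u_h=\nu_h=0$.
\end{lemma}

\begin{proof}
Evaluating $M_j$ at penalty $b_{j-1}$ gives $(b_j-b_{j-1})u_j\le F(g,b_j)-F(g,b_{j-1})$. Summing over $j$ yields $\frac45\sum_jb_ju_j\le\frac32G$, which proves the first claim. Since $b_h\ge2G>F(g,b_h)$, we have $u_h=0$. Finally, the alternating path of an $h$-chain would have length at most
\[
2\big(2c(M_h)+\Gamma\sigma b_h\big)\le(3+2\Gamma\sigma)b_h<\ell_h,
\]
contrary to the definition of a chain.
\end{proof}

At the start of Step 2, the state is stable and $a$ cannot settle. Lemmas~\ref{lem:cap} and~\ref{lem:reject} therefore give $\lev(a)<h$, as promised.

\begin{lemma}\label{lem:slots}
At most $N$ slots have level $1$. For $1\le j<h$, at most $\kappa^2(u_j+\nu_j)$ slots have level $j+1$.
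\end{lemma}

\begin{proof}
The first claim holds because $t\le N$. For the second, fix a level-$j$ cell $C$ and a level-$(j+1)$ cell $T$. Consider the last time a request with home $C$ opens a slot at $T$. At that time $T$ has a live server, so all slots opened earlier at $T$ are still open. By Lemma~\ref{lem:inv}(c), those opened from $C$ are held by requests with home $C$.

Step 1 has just ended, so the state is stable and neither these requests nor $a$ can settle. By Lemma~\ref{lem:cap}, at most $\cp(C)$ slots are ever opened from $C$ at $T$. Each $C$ has at most $\kappa$ choices of $T$, and \eqref{eq:capsum} completes the proof.
\end{proof}

It remains to bound the distance from each request to the slot opened in its round. Put
\[
X:=G+\sum_{j=1}^h\ell_j(u_j+\nu_j).
\]

\begin{lemma}\label{lem:travel}
Every round terminates, and $\sum_{i\le t}\big(d(r_i,T_i)+\ell(T_i)\big)=O(X)$.
\end{lemma}

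\begin{proof}
Define the nonnegative potentials
\[
\Pi:=\sum_{r\text{ hosted}}\big(d(r,\mathrm{host}(r))+2w(r)\big)+\sum_{r\text{ parked}}(5\sigma+2)w(r),
\qquad
\Phi:=\frac{W(A,B)}{\varepsilon}+4\sigma\Pi .
\]
Both start at zero. We consider the three operations in turn.

\emph{Release.} Let $z:=\max\{w(s),d(r,s)\}$. By \eqref{eq:lip}, $w(r)\le\sigma z$, so $\Pi$ increases by at most $3\sigma z$. Thus $\Phi$ decreases by at least $(\Gamma-12\sigma^2)z\ge z$.

\emph{Swap.} By the triangle inequality, the total distance to hosts increases by at most $d(r,s)\le w(r)$. The term $2w(r)$ disappears, so $\Pi$ decreases by at least $w(r)$. The term $W/\varepsilon$ increases by at most $w(r)$. Thus $\Phi$ decreases by at least $w(r)$.

\emph{Push.} Let $r'$ be the request that was hosted by $s$, and let $w:=w(a)=w(r)$. Passing a slot from $r$ to $a$ leaves $\Pi$ unchanged, so $\Pi$ decreases by exactly $z:=d(r',s)+2w(r')$. From \eqref{eq:lip} and $d(r,r')\le w+d(r',s)$, we get
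\[
w\le\max\{\sigma w(r'),\,d(r',s)\}\le\sigma z .
\]
Hence $\Phi$ decreases by at least $4\sigma z-w\ge2w+d(r',s)$. This is at least $d(a,r')$, the distance between the old and the new active request.

Each operation decreases $\Phi$ by at least $\ell_0$, so every round terminates.

We now bound the increases of $\Phi$. By Lemma~\ref{lem:slots} and $N\ell_1=\sigma G$, we have $\sum_i\ell(T_i)=O(X)$. Step 2 increases $\Phi$ by $O(\ell(T_i))$ in round $i$, and hence by $O(X)$ in total. By Lemma~\ref{lem:inv}(c), turning a parked request into a hosted one does not increase $\Phi$, and parked requests never change level.

The only other increase occurs when refreshing $D_{j+1}$ raises hosted requests from level $j$ to level $j+1$. This costs $O(\ell_j)$ per request. For $j=0$ it happens at most once per request, for a total of $O(G)$. For $j\ge1$, each level-$j$ cell $C$ enters $D_{j+1}$ at most once. The state is stable just before it does, so $C$ contains at most $\cp(C)$ hosted requests by Lemma~\ref{lem:cap}. By \eqref{eq:capsum}, these increases also total $O(X)$.

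Consequently, the distances between consecutive active requests sum to $O(X)$ over all pushes. The last active request of round $i$ is within $5\ell(T_i)$ of $T_i$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Match $r_i$ to the server $s_i$ from Lemma~\ref{lem:serve}. The slots do not depend on the random choices made there. Since $d(r_i,s_i)\le d(r_i,T_i)+\ell(T_i)+d(T_i,s_i)$, the expected cost is $O(X)$ by Lemmas~\ref{lem:serve} and~\ref{lem:travel}. Lemma~\ref{lem:reject} gives the stated bound.
\end{proof}

\subsection{Applications}\label{sec:apply}

Table~\ref{tab:apply} summarizes our three choices of parameters. The two randomized choices rely on the fact that chains force $F$ to be curved.

\begin{table}[h]
\centering
\caption{Instances of the meta-algorithm, up to constant factors. Here $L=\log N$.}\label{tab:apply}
\begin{tabular}{llll}
\toprule
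Setting & Tilt & Slack $\varepsilon$ & Cost divided by $G$\\
\midrule
Normed, randomized & random linear & $L^{-1/2}$ & $L^{1/2}$\\
Doubling, randomized & random multiscale & $L^{-3/4}(\log L)^{-1/4}$ & $L^{3/4}(\log L)^{1/4}$\\
Normed, deterministic & zero & constant & $L+t^{1-1/m}$\\
\bottomrule
\end{tabular}
\end{table}

Put $\delta:=8\Gamma\sigma\varepsilon$. For $\varphi:V\to\R$, define the second difference
\[
\Delta_{j,\varphi}(g):=2F(g,b_j)-F(g+\delta\varphi,b_j)-F(g-\delta\varphi,b_j).
\]
A family $\mathcal F$ of functions \emph{separates level $j$} if, whenever $\ell_j\le d(x,y)\le3\ell_j$, some $\varphi\in\mathcal F$ has $|\varphi(x)-\varphi(y)|\ge\ell_j/2$.

\begin{lemma}\label{lem:flip}
If $\mathcal F$ separates level $j$, then $\ell_j\nu_j\le\frac4\delta\sum_{\varphi\in\mathcal F}\Delta_{j,\varphi}(g)$.
\end{lemma}

\begin{proof}
Fix $\nu_j$ disjoint chains and a function $\varphi\in\mathcal F$. Write $\varphi[M]:=\sum_{(r,s)\in M}(\varphi(s)-\varphi(r))$. Flipping one chain increases $c(M)+b_ju(M)$ by at most $(\Gamma\sigma+1)b_j\le\delta\ell_j/4$. It changes $\varphi[M]$ by exactly $\varphi(x_0)-\varphi(y_p)$.

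Let $\nu^+$ count the chains with $\varphi(y_p)-\varphi(x_0)\ge\ell_j/2$, and let $\nu^-$ count those with $\varphi(y_p)-\varphi(x_0)\le-\ell_j/2$. Flipping the first group, or the second, gives respectively
\[
F(g\pm\delta\varphi,b_j)\le F(g,b_j)\pm\delta\varphi[M_j]-\nu^\pm\delta\ell_j/4 .
\]
Adding the two inequalities yields $\Delta_{j,\varphi}(g)\ge(\nu^++\nu^-)\delta\ell_j/4$. Every chain is counted for some $\varphi\in\mathcal F$.
\end{proof}

\begin{fact}\label{fact:concave}
Let $\psi:[-\beta,\beta]\to[0,\frac32G]$ be concave, and let $\theta$ be uniform on $[-\alpha,\alpha]$, where $\delta\le\alpha\le\beta/4$. Then
\[
\E\big[2\psi(\theta)-\psi(\theta+\delta)-\psi(\theta-\delta)\big]\le\frac{3\delta^2G}{\alpha\beta}.
\]
\end{fact}

\begin{proof}
By concavity, $\psi$ is $(3G/\beta)$-Lipschitz on $[-\beta/2,\beta/2]$. Let $v(x):=\psi(x)-\psi(x-\delta)$, so that $|v|\le3\delta G/\beta$ on $[-\alpha,\alpha+\delta]$. The expectation equals
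\[
\frac1{2\alpha}\int_{-\alpha}^{\alpha}\big(v(x)-v(x+\delta)\big)\,dx
=\frac1{2\alpha}\Big(\int_{-\alpha}^{-\alpha+\delta}v-\int_{\alpha}^{\alpha+\delta}v\Big)\le\frac{3\delta^2G}{\alpha\beta}.\qedhere
\]
\end{proof}

We now prove the upper bounds for normed spaces. Their optimality is shown in Section~\ref{sec:lower}.

\begin{proof}[Proof of Theorem~\ref{thm:normed}]
At a constant loss, we may assume that the space is $\R^m$ with the maximum norm. Set
\[
\alpha:=\frac1{8m},\qquad\beta:=\frac1{2m},\qquad\varepsilon:=\frac1{64m\Gamma\sigma\sqrt{\log N}},
\]
so that $\delta\le\alpha$ and $h=O(\log N)$. Draw $\theta$ uniformly from $[-\alpha,\alpha]^m$, and let $g(x):=\langle\theta,x\rangle$. This function remains a tilt when one coordinate of $\theta$ ranges over $[-\beta,\beta]$.

The $m$ coordinate functions separate every level. Apply Lemma~\ref{lem:flip}, and then apply Fact~\ref{fact:concave} to each coordinate of $\theta$ with the others fixed. We obtain
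\[
\E[\ell_j\nu_j]\le\frac{12m\delta G}{\alpha\beta}=O(\varepsilon G)\qquad\text{for every }j.
\]
By Theorem~\ref{thm:main}, the expected cost is $O(G/\varepsilon+h\varepsilon G)=O(G\sqrt{\log N})$. Lemma~\ref{lem:guess} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Take $g=0$ and $\varepsilon=1/(32\Gamma\sigma)$, so that $\ell_h=O(G)$. By Definition~\ref{def:chain} and the triangle inequality, the $M_j$-edges of a $j$-chain have total length at least $(\ell_j-\Gamma\sigma b_j)/2\ge\ell_j/4$. Since $F(0,b_j)\le G$, we get $u_j+\nu_j=O(G/\ell_j)$.

It follows that $X=O(G\log N)$. Moreover, by Lemma~\ref{lem:slots} and $m\ge2$,
\[
\sum_{i\le t}\ell(T_i)^m=O\Big(\sum_{j=0}^{h-1}G\ell_j^{m-1}\Big)=O(G^m).
\]
Lemma~\ref{lem:travel} and the deterministic part of Lemma~\ref{lem:serve} bound the cost by $O(G\log N+Gt^{1-1/m})$. Lemma~\ref{lem:guess} completes the proof.
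\end{proof}

A doubling metric need not have a bounded family of Lipschitz functions that separates all levels. In Appendix~\ref{app:doubling}, we prove Theorem~\ref{thm:doubling} by combining separate families with small random coefficients.

Finally, consider the parsimonious model of \cite{SV26}. Fix an optimal perfect matching, and let $O_t$ be the set of servers it assigns to $R_t$. In rounds $t=k,2k,\dots$, the algorithm receives a set $P_t\subseteq S$ of size $t$, chosen independently of its random bits. The error in round $t$ is $\eta_t:=\dist(P_t,O_t)$, and $\eta$ is the sum of these errors.

\begin{corollary}\label{cor:pars}
For every normed space of fixed dimension and every $k\ge2$, there is a randomized algorithm that uses one prediction every $k$ rounds and has expected cost at most
\[
\min\Big\{O(\sqrt{\log k})\cdot(\OPT_n+\eta),\ \ O(\sqrt{\log (n+1)})\cdot\OPT_n\Big\}.
\]
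The same holds with the ratios of Theorems~\ref{thm:doubling} and~\ref{thm:det} in their respective settings.
\end{corollary}

The proof uses the virtual predictions of Shin and Vajanopath and is given in Appendix~\ref{app:deferred}.

\section{Lower Bounds}\label{sec:lower}

The matching lower bounds follow from known constructions.

\begin{theorem}\label{thm:lower}
In every normed space of fixed dimension $m\ge1$, randomized algorithms have competitive ratio $\Omega(\sqrt{\log n})$, and deterministic algorithms have ratio $\Omega(n^{1-1/m})$. With a perfect prediction every $k$ rounds, where $2\le k\le n$, the same bounds hold with $k$ in place of $n$.
\end{theorem}

\begin{proof}
Peserico and Scquizzato \cite{PS23} show that no randomized algorithm on the line is $\frac1{15}\sqrt{\log(n'+1)}$-competitive with $n'=2^i-1$ servers. Every normed space contains a line.

For the deterministic bound (cf.\ \cite{NR17}), place $n'$ servers at pairwise distance at least $1$ in a ball of radius $O((n')^{1/m})$. Issue the first request at a point of the ball without a server. Issue each later request at the server that the algorithm has just used. The algorithm pays at least $n'-1$, while the optimum pays only for the first request.

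Now add $n-n'$ servers at one very distant point, and request that point in the last $n-n'$ rounds. Using a distant server earlier costs more than any matching of the original instance, so both bounds persist. For the first claim, take the largest admissible $n'\le n$. For the second, take the largest admissible $n'\le k-1$, so that the hard instance ends before the first prediction.
\end{proof}

\section{Conclusion}

We have shown that the competitive ratio of online metric matching in $\R^m$, for fixed $m\ge2$, is $\Theta(\sqrt{\log n})$ with randomization and $\Theta(n^{1-1/m})$ without it. With one perfect prediction every $k$ rounds, the same bounds hold with $k$ in place of $n$.

Several questions remain. For doubling metrics, we do not know whether the exponent $3/4$ can be lowered to $1/2$. Our constants grow exponentially with the dimension, and a polynomial dependence would be of interest. Our results do not settle whether general metrics admit an $O(\log n)$-competitive algorithm.

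\section*{Impact Statement}
The contributions of this work are mathematical. The algorithms have not been evaluated on data, and their constants have not been optimized for practical use.

\appendix

\section{Further Related Work}\label{app:rel}

\paragraph{Other Metrics and Models}
Raghvendra \cite{Rag18} gave a deterministic $O(\log n)$ bound on the line. For independent requests from a known common distribution, the $O((\log\log\log n)^2)$ ratio of Gupta et al.\ \cite{GGPW19} was recently improved to a constant; see, e.g., \cite{FMV26,FK26}. Euclidean instances with distributional assumptions are studied in \cite{YY24,LVY25}. Harada \cite{Har26} obtains a constant ratio on the line with $O(\sqrt{\log n})$ amortized reassignments. Our results assume neither random inputs nor reassignments.

\paragraph{Origins of the Techniques}
Maintaining an auxiliary offline matching goes back to \cite{KP93,KMV94}. Weighing the net cost of an augmenting path against its length is the idea behind Raghvendra's robust matching algorithm \cite{Rag16}. Counting unmatched vertices by disjoint long alternating paths follows Hopcroft and Karp \cite{HK73}. Matching with penalties is a standard offline problem; see, e.g., \cite{OPS26}.

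Random linear perturbations are a familiar way to stabilize an optimizer \cite{KV05}. In Appendix~\ref{app:doubling}, the separating functions are built from colored nets as in Assouad's embedding \cite{Ass83}, and the Lipschitz envelope is McShane's \cite{McS34}.

\section{Doubling Metrics}\label{app:doubling}

In this appendix we prove Theorem~\ref{thm:doubling}. Let $L:=\log N$, and set
\[
\varepsilon:=L^{-3/4}(\log L)^{-1/4},\qquad\alpha:=\frac1{C_0\sqrt{L\log L}},
\]
where $C_0$ is a large constant fixed below. We take $N_0$ large enough that $\varepsilon$ is a valid slack, $h\le L$, and $\delta\le\alpha\le1/16$.

\paragraph{The Tilt}
For each $j\in\{1,\dots,h\}$, take a maximal $(\ell_j/4)$-separated subset of $V$. Split it into $\chi=O(1)$ classes $Z_{j,1},\dots,Z_{j,\chi}$, each of which is $5\ell_j$-separated. Define the $1$-Lipschitz functions
\[
\varphi_{j,i}(x):=\min\{\ell_j,\,d(x,Z_{j,i})\}.
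\]
They separate level $j$. Indeed, let $\ell_j\le d(x,y)\le3\ell_j$, and choose $i$ with $\varphi_{j,i}(x)\le\ell_j/4$. Then $y$ is at least $3\ell_j/4$ from the point of $Z_{j,i}$ nearest to $x$, and at least $\ell_j$ from the other points of $Z_{j,i}$.

Draw $\theta_{j,i}$ independently and uniformly from $[-\alpha,\alpha]$, and put
\[
f:=\sum_{j,i}\theta_{j,i}\varphi_{j,i},\qquad \widehat f(x):=\min_{y\in V}\{f(y)+d(x,y)/8\}.
\]
The envelope $\widehat f$ is $\frac18$-Lipschitz and satisfies $\widehat f\le f$. We use the tilt $g:=\widehat f$. It is not linear in the coefficients, but the next lemma shows that it is nearly linear at a typical point.

\begin{lemma}\label{lem:envelope}
If $C_0$ is large enough, then for every $x\in V$,
$\Pr[f(x)-\widehat f(x)>G/N^2]\le L^{-2}$.
The same holds if one term is omitted from $f$.
\end{lemma}

\begin{proof}
We may assume $2\chi\alpha\le1$. Then $f$ is $L$-Lipschitz, and any two of its values differ by at most $\ell_h$. If the event occurs, some $y$ satisfies
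\[
f(x)-f(y)>d(x,y)/8+G/N^2 .
\]
Hence $G/(LN^2)\le d(x,y)\le8\ell_h$, so $d(x,y)$ lies in one of $O(L)$ fixed ranges $[\lambda,2\lambda]$.

For each range, fix a maximal $\frac{\lambda}{16L}$-separated subset of $\{y:\lambda\le d(x,y)\le2\lambda\}$. It has at most $(256L)^m$ points. If the event occurs, one of these points $y'$ has $f(x)-f(y')>\lambda/16$.

For fixed $y'$, this difference is a sum of at most $\chi L$ independent centered variables in $[-2\alpha\lambda,2\alpha\lambda]$. By Hoeffding's inequality, it exceeds $\lambda/16$ with probability at most
\[
\exp\Big(-\frac1{2048\chi L\alpha^2}\Big)=\exp\Big(-\frac{C_0^2\log L}{2048\chi}\Big).
\]
A union bound over $O(L^{m+1})$ points completes the proof.
\end{proof}

Next we show that the optimum is insensitive to such errors. For a function $p$, write $p(R):=\sum_{r\in R}p(r)$, and similarly $p(S)$. Fix a penalty $b$, and let
\[
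U(g):=F(g,b)+g(R)-g(S).
\]
Since $U-F$ is linear in $g$, the two functions have the same second differences.

\begin{lemma}\label{lem:stability}
Let $g$ and $g'$ be tilts, and let $e:=|g-g'|$. Then
\[
|U(g)-U(g')|\le\sum_{(r,s)\in J}\min\{2d(r,s),\ e(r)+e(s)\}.
\]
\end{lemma}

\begin{proof}
By definition,
\[
U(g)=\min_M\Big\{\sum_{(r,s)\in M}d(r,s)+\sum_{r\text{ unmatched}}(b+g(r))-\sum_{s\text{ unmatched}}g(s)\Big\}.
\]
By LP duality for bipartite matching, this equals the maximum of $\sum_rp_r-\sum_sp_s$ subject to $p_r-p_s\le d(r,s)$, $p_r\le g(r)+b$, and $p_s\ge g(s)$.

Given a feasible solution, let $p(x):=\min\{g(x)+b,\ \min_s(p_s+d(x,s))\}$. This function is $1$-Lipschitz and lies between $g$ and $g+b$. It satisfies $p(r)\ge p_r$ and $p(s)\le p_s$. Conversely, every such function is dual feasible. Therefore
\[
U(g)=\max\{p(R)-p(S):\ p\text{ is $1$-Lipschitz and }g\le p\le g+b\}.
\]

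Let $p$ be optimal for $g$. Then $p':=\min\{\max\{p,g'\},g'+b\}$ is feasible for $g'$. The function $q:=p-p'$ is $2$-Lipschitz and satisfies $|q|\le e$. As $J$ is a perfect matching,
\[
U(g)-U(g')\le\sum_{(r,s)\in J}\big(q(r)-q(s)\big),
\]
which is at most the claimed bound. The other direction is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:doubling}]
Fix $j$ and $i$, and abbreviate $\varphi:=\varphi_{j,i}$ and $\theta:=\theta_{j,i}$. Let
\[
f_0:=f-\theta\varphi,\qquad g':=\widehat{f_0}+\theta\varphi .
\]
Then $g-g'=(\widehat f-f)-(\widehat{f_0}-f_0)$. By Lemma~\ref{lem:envelope}, each fixed point has $|g-g'|\le G/N^2$ except with probability $2L^{-2}$.

For $z\in\{0,\delta,-\delta\}$, both $g+z\varphi$ and $g'+z\varphi$ are tilts. The matching $J$ is not random, has length at most $G$, and has at most $N$ edges of nonzero length. Lemma~\ref{lem:stability} with $b=b_j$ therefore gives
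\[
\E\big|U(g+z\varphi)-U(g'+z\varphi)\big|\le\frac{2G}N+\frac{8G}{L^2}=O(G/L^2).
\]

Now condition on all coefficients other than $\theta$. The map $\theta\mapsto F(\widehat{f_0}+\theta\varphi,b_j)$ is concave, with values in $[0,\frac32G]$ on $[-\frac14,\frac14]$. Fact~\ref{fact:concave} gives $\E[\Delta_{j,\varphi}(g')]\le12\delta^2G/\alpha$. Hence
\[
\E[\Delta_{j,\varphi}(g)]=O(\varepsilon^2G/\alpha+G/L^2).
\]
By Lemma~\ref{lem:flip}, $\E[\ell_j\nu_j]=O(\varepsilon G/\alpha+G/(\varepsilon L^2))$. Since $h\le L$, Theorem~\ref{thm:main} bounds the expected cost by
\[
O\Big(\frac G\varepsilon+\frac{L\varepsilon G}\alpha\Big)=O\big(G\,L^{3/4}(\log L)^{1/4}\big).
\]
Lemma~\ref{lem:guess} completes the proof.
\end{proof}

\section{Other Deferred Proofs}\label{app:deferred}

\begin{proof}[Proof of Lemma~\ref{lem:ftp}]
Let $S_t$ be the set of servers used after round $t$, and put $\Psi_t:=\dist(S\setminus S_t,S\setminus P_t)$. Serve $r_t$ by its partner $s_t$ in a minimum-cost perfect matching between $S\setminus S_{t-1}$ and $(S\setminus P_t)\cup\{r_t\}$. By the triangle inequality,
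\[
d(r_t,s_t)+\Psi_t\le\Psi_{t-1}+\dist\big(S\setminus P_{t-1},(S\setminus P_t)\cup\{r_t\}\big)
=\Psi_{t-1}+\dist(P_t,P_{t-1}\cup\{r_t\}).
\]
Sum over the rounds and use $\Psi_0=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:guess}]
While $\OPT_t=0$, serve each request by a co-located server, and let $P_t$ be the set of servers used. Afterwards, let $G_t$ be the least integer power of $2$ that is at least $\OPT_t$. Let $N_t$ be the least number of the form $N_0^{2^i}$, with $i\ge0$, that is at least $t$.

Whenever the pair $(G_t,N_t)$ changes, start a new simulated run with these parameters, and feed it all requests from the beginning. Let $P_t$ be the set of servers used by the current run, and apply Lemma~\ref{lem:ftp}.

Within a run, $\dist(P_t,P_{t-1}\cup\{r_t\})$ is the cost of that run in round $t$. When a new run starts, this quantity is at most $\dist(P_t,R_t)+\dist(R_{t-1},P_{t-1})$, which is bounded by the costs so far of the new and the old run. The total cost is thus at most twice the sum of the costs of all runs.

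Up to round $t$, the run with parameters $(G,N)$ has expected cost $O(G\rho(\min\{N,t\}))$. Each of our three ratios satisfies $\rho(x^2)\ge1.1\rho(x)$ for large $x$. Summing over all $G\le G_t$ and $N\le N_t$ therefore gives $O(G_t\rho(t))=O(\rho(t))\cdot\OPT_t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pars}]
Let $\mathcal A$ be our strongly $\rho$-competitive algorithm, and put $P_0:=\emptyset$ and $\eta_0:=0$. As in \cite{SV26}, after round $ik$ we run a fresh copy of $\mathcal A$ on the servers $S\setminus P_{ik}$ for up to $k-1$ rounds. In each of these rounds, let $P_t$ consist of $P_{ik}$ and the servers used so far by this copy. We apply Lemma~\ref{lem:ftp} to the resulting sets.

Let $X_i$ be the cost of this copy. Let $o_i$ be the cost that the fixed optimal matching pays for the requests of rounds $ik+1,\dots,\min\{(i+1)k,n\}$. By \cite[Lemma 3.3]{SV26}, the requests given to the copy can be matched into $S\setminus P_{ik}$ at cost at most $o_i+\eta_{ik}$. Hence $\E[X_i]\le\rho(k)(o_i+\eta_{ik})$.

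The rounds handled by the copy contribute $X_i$ to the sum in Lemma~\ref{lem:ftp}. By the triangle inequality, round $(i+1)k$, if it exists, contributes at most $\eta_{(i+1)k}+o_i+X_i+\eta_{ik}$. The total expected cost is therefore $O(\rho(k))\cdot(\OPT_n+\eta)$.

Finally, by \cite[Theorem 2.3]{SV26}, any two online matching algorithms can be combined deterministically into one whose expected cost is at most $9$ times the smaller of their expected costs. Combine the algorithm above with $\mathcal A$.
\end{proof}

\end{document}
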